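\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\RP}{\mathrm{RP}}

\begin{document}
\title[The Hardness of Counting Orbits]{P\'olya-Boltzmann Distributions, Cycle Pointing, and the Hardness of Counting Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of orbits of a permutation group of degree $n$, acting on the words over any fixed alphabet with at least two letters, is NP-hard to approximate, even within a factor $2^{\gamma n}$ for some $\gamma>0$. Moreover, unless $\NP=\RP$, no polynomial-time algorithm samples these orbits within total variation distance $1-1/\mathrm{poly}(n)$ of the uniform distribution. This settles questions of Goldberg and Jerrum from the early 1990s, for which only \#BIS-hardness was known. The approach is to build a group whose P\'olya-Boltzmann distribution imitates a hard-core model, and to recover an independent set from the stabilizer of a word in a random orbit. For every prime $p$, the results hold already for $p$-groups whose orbits on positions have size at most $p^2$.
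\end{abstract}

\maketitle

\section{Introduction}

P\'olya theory~\cite{Polya} is the classical tool for counting up to symmetry. In its basic setting, a group $G$ of permutations of $n$ positions acts on the words of length $n$ over an alphabet with $k$ letters, and the unlabeled structures are the orbits of this action. Necklaces, unlabeled graphs, and the substitution isomers of a molecule all arise in this way. The number of orbits is
\begin{equation}\label{eq:polya}
N(G)=\frac1{|G|}\sum_{g\in G}k^{\cyc(g)},
\end{equation}
where $\cyc(g)$ is the number of cycles of $g$, fixed points included. A group given by generators can have exponentially many elements, so this formula is not an efficient algorithm. One therefore asks whether $N(G)$ can be computed, or at least approximated, in polynomial time, and whether an orbit can be drawn almost uniformly at random.

For structures with a recursive decomposition, Bodirsky, Fusy, Kang, and Vigerske~\cite{BFKV} gave a general method for both tasks. They pass from unlabeled structures to their symmetries, give each symmetry a Boltzmann weight according to its cycles, and follow these weights through sums, products, and substitutions. They also introduce \emph{cycle pointing}, in which a cycle of an automorphism is marked. This operation is unbiased, and it gives access to the symmetries of an unlabeled structure.

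For an arbitrary group, Jerrum~\cite{Je93,Je95} proposed a Markov chain, now called the Burnside process, and raised the question of efficient sampling. The chain mixes rapidly in some cases~\cite{Di}, but Goldberg and Jerrum~\cite{GJ02} found groups for which it does not. That result concerns one algorithm and leaves the complexity of the problem open.

On the counting side, Goldberg~\cite{Go93} showed that computing $N(G)$ exactly is \#P-hard. The same article shows that the right-hand side of~\eqref{eq:polya} is NP-hard to approximate when $k$ is a positive \emph{non-integer}. The integer case, where the sum counts orbits, remained open; see the survey~\cite{Go01}. Goldberg and Jerrum~\cite{GJ13} later proved that it is at least as hard as \#BIS, the approximate counting of independent sets in bipartite graphs. They present this as a partial resolution of a question that they first posed in 1992. To our knowledge it is the best lower bound so far. It does not give NP-hardness, since \#BIS is a problem of presumed intermediate complexity~\cite{DGGJ}.

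In this paper we answer both questions. For every fixed $k\geq2$ there is $\gamma>0$ such that approximating $N(G)$ within a factor $2^{\gamma n}$ is NP-hard (Theorem~\ref{thm:count}). As $1\leq N(G)\leq k^n$, this is optimal up to the value of $\gamma$. Unless $\NP=\RP$, no polynomial-time sampler comes within total variation distance $1-1/\mathrm{poly}(n)$ of the uniform distribution on orbits (Theorem~\ref{thm:sample}). Both results hold for $2$-groups whose orbits on positions have size at most four. For such groups the equivalence of two words can be tested in polynomial time~\cite{Luks}, so the hardness does not come from isomorphism testing.

We use substitution, a classical operation also treated in~\cite{BFKV}, to build hard instances. To see how, note that the weight $k^{\cyc(g)}$ favors the identity, so that~\eqref{eq:polya} resembles the partition function of a ferromagnet. For abelian groups, such as those used in~\cite{GJ13}, a correlation inequality makes this precise. Substitution breaks the inequality. If a symmetry fixes the atoms of a core structure, then the components substituted at these atoms carry independent symmetries. If it rotates the core, then they are copies of a single symmetry, and fewer choices remain. Thus moving the core makes it less likely that the components move. We amplify this repulsion until the Boltzmann distribution on symmetries concentrates on nearly maximum independent sets of a given graph. A sampler returns only a word, without a symmetry, but the cycles that can be pointed in this word reveal the independent set.

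Three further ingredients are borrowed. Parity checks that make a block of variables act as one switch appear in~\cite{GJ13}. Tuning a weight by series and parallel composition is standard~\cite{JVW}. The passage from a hard-core model of large activity to the independence number follows~\cite{LV}.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} recalls symmetries, cycle pointing, and the hardness result from which we start. In Section~\ref{sec:linked} we introduce linked products of permutation groups and exhibit the repulsion caused by substitution. Section~\ref{sec:enum} applies these constructions to approximate counting, and Section~\ref{sec:sampling} to random generation.

\section{Preliminaries}\label{sec:prelim}

Throughout, an integer $k\geq2$ and a prime $p$ are fixed, and constants may depend on both. We write $\cG_p$ for the class of permutation groups whose order is a power of $p$ and whose orbits on positions have size at most $p^2$. As an input, a group is given by a list of generating permutations.

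\subsection{Words and symmetries}
Let $G$ be a permutation group on a set $\Omega$ of $n$ positions. A \emph{word} is a map $x:\Omega\to\{1,\dots,k\}$, and $g\in G$ sends $x$ to $x\circ g^{-1}$. The stabilizer of $x$ is denoted by $\Aut(x)$, and its elements are the \emph{automorphisms} of $x$. Unless stated otherwise, an \emph{orbit} is an orbit of words. A \emph{symmetry} is a pair $(x,g)$ with $g\in\Aut(x)$.

\begin{definition}
The \emph{P\'olya-Boltzmann distribution} on $G$ is given by
\[
\mathbb{P}(g)=\frac{k^{\cyc(g)}}{|G|\,N(G)}.
\]
\end{definition}

This is the distribution of~\cite{BFKV} with weight $k$ on every cycle. The following form of the orbit counting lemma relates it to the uniform distribution on orbits.

\begin{lemma}[orbits and symmetries]\label{lem:sym}
Each orbit gives rise to exactly $|G|$ symmetries. If $E\subseteq G$ is closed under conjugation, and $x_O$ is any word in the orbit $O$, then
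\[
\mathbb{P}(E)=\frac1{N(G)}\sum_{O}\frac{|E\cap\Aut(x_O)|}{|\Aut(x_O)|}.
\]
\end{lemma}
\begin{proof}
A permutation $g$ fixes $k^{\cyc(g)}$ words, so there are $\sum_{g\in E}k^{\cyc(g)}$ symmetries $(x,g)$ with $g\in E$. An orbit $O$ consists of $|G|/|\Aut(x_O)|$ words with conjugate stabilizers. It therefore contributes $|G|\,|E\cap\Aut(x_O)|/|\Aut(x_O)|$ of these symmetries.
\end{proof}

\subsection{Cycle pointing}
A \emph{cycle-pointed word} is a pair $(x,c)$ where $c$ is a cycle of some automorphism of $x$. It is \emph{symmetric} if $c$ has length at least two. By the unbiased pointing theorem of~\cite{BFKV}, which is equivalent to Parker's lemma~\cite{Ca}, each orbit of words gives rise to $n$ orbits of cycle-pointed words. They are equally likely to be obtained by choosing a uniform automorphism and marking its cycle through a uniform position.

Thus a cycle that can be pointed is seen by a fair share of the automorphisms. We need a similar fact for two cycles at once. A \emph{flag} is an orbit of $G$ on positions that has size $p$, and on which $G$ induces a cyclic group of order $p$. A word $x$ \emph{can be pointed in} a flag $F$ if there is a symmetric cycle-pointed word $(x,c)$ with $c$ inside $F$. This property depends only on the orbit of $x$.

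\begin{lemma}[pointing in two flags]\label{lem:point}
If $x$ can be pointed in each of two flags, then at least a quarter of the automorphisms of $x$ act nontrivially on both.
\end{lemma}
\begin{proof}
The actions on the two flags give a homomorphism $\Aut(x)\to\F_p^2$ whose image projects onto each coordinate. The image is therefore the whole plane, or a line other than the two axes. The proportion of its elements with both coordinates nonzero is $(1-1/p)^2$ or $1-1/p$, respectively.
\end{proof}

\subsection{Independent sets}
For a graph $H$, let $\alpha(H)$ be the maximum size of an independent set. For a set $T$ of vertices, let $e(T)$ be the number of edges with both ends in $T$. Deleting one end of each of these edges leaves an independent set, so
\begin{equation}\label{eq:alpha}
|T|-e(T)\leq\alpha(H).
\end{equation}
We reduce from the following consequence of the PCP theorem~\cite{ALMSS}.

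\begin{proposition}[\cite{AK,CC}]\label{prop:gap}
There is a rational $\epsilon>0$ for which the following problem is NP-hard: given a $3$-regular graph $H$ with $m$ vertices and an integer $s\leq m$, distinguish the case $\alpha(H)\geq s$ from the case $\alpha(H)\leq s-\epsilon m$.
\end{proposition}

\section{Linked Products}\label{sec:linked}

In this section we describe how small groups are assembled, and we compute the weights of the two kinds of groups that we assemble.

\subsection{Components and the product rule}

\begin{definition}
A \emph{component} is a permutation group $\Gamma$ together with a surjective homomorphism $\pi:\Gamma\to\F_p^d$. For $a\in\F_p^d$ we set
\[
f(a):=\frac1{|\ker\pi|}\sum_{h\in\pi^{-1}(a)}k^{\cyc(h)},\qquad w(a):=\frac{f(a)}{f(0)},
\]
and we call $w$ the \emph{weight} of the component.
\end{definition}

\begin{definition}
Let $(\Gamma_i,\pi_i)_{i\in I}$ be components on disjoint sets $\Omega_i$, and let $Q$ be a finite vector space over $\F_p$. Let $\ell_i:Q\to\F_p^{d_i}$ be linear maps, called \emph{links}, whose kernels intersect in $\{0\}$. The \emph{linked product} is the group
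\[
G:=\Big\{(h_i)_{i\in I}\in\prod_{i\in I}\Gamma_i\ \Big|\ \text{there is }q\in Q\text{ with }\pi_i(h_i)=\ell_i(q)\text{ for all }i\Big\},
\]
acting on the union of the $\Omega_i$. The vector $q$ is unique. It is called the \emph{state} of $g=(h_i)_{i\in I}$ and is denoted by $\varphi(g)$.
\end{definition}

The map $\varphi:G\to Q$ is a surjective homomorphism with kernel $\prod_i\ker\pi_i$. In particular, conjugate elements have the same state. The group $G$ is generated by the groups $\ker\pi_i$ together with one preimage of each vector in a basis of $Q$.

\begin{proposition}[rules for linked products]\label{prop:product}
Let $G$ be a linked product as above.
\begin{enumerate}
\item $N(G)=|Q|^{-1}\prod_if_i(0)\cdot\sum_{q\in Q}\prod_iw_i(\ell_i(q))$.
\item Under the P\'olya-Boltzmann distribution, the probability of the state $q$ is proportional to $\prod_iw_i(\ell_i(q))$.
\item For a word $x$, let $S_i$ be the image under $\pi_i$ of the stabilizer of $x|_{\Omega_i}$ in $\Gamma_i$. Then $\varphi(\Aut(x))=\{q\in Q\mid\ell_i(q)\in S_i\text{ for all }i\}$.
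\end{enumerate}
\end{proposition}
\begin{proof}
We have $\varphi^{-1}(q)=\prod_i\pi_i^{-1}(\ell_i(q))$, and the number of cycles is additive over the sets $\Omega_i$. Hence
\[
\sum_{g\in\varphi^{-1}(q)}k^{\cyc(g)}=\prod_i|\ker\pi_i|\,f_i(\ell_i(q)).
\]
Since $|G|=|Q|\prod_i|\ker\pi_i|$, this gives (1) and (2). For (3), an element of $\varphi^{-1}(q)$ fixes $x$ if and only if each $h_i$ fixes $x|_{\Omega_i}$, and the $h_i$ can be chosen independently.
\end{proof}

\subsection{Basic components}
We use the notation
\[
\kappa:=k^{1-p},\qquad \mu:=(p-1)\kappa,\qquad \rho:=\frac{1-\kappa}{1+\mu},\qquad \psi_j:=\frac{1-\rho^j}{1+(p-1)\rho^j}.
\]
Since $0<\rho<1$, the sequence $(\psi_j)_{j\geq1}$ is positive, strictly increasing, and tends to $1$. Its first term is $\psi_1=\kappa$.

\emph{Parity components.}
The component $E_j$ is the group $\F_p^j$ acting on $\{1,\dots,j\}\times\F_p$, where $z=(z_1,\dots,z_j)$ maps $(i,y)$ to $(i,y+z_i)$. Its homomorphism is $\pi(z)=\sum_iz_i$.

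\emph{The substitution component.}
The component $W$ is obtained by substituting a $p$-cycle at each atom of a core $p$-cycle. Formally, it is the wreath product acting on $\F_p\times\F_p$ in which the element $(z;b)$, with $z=(z_i)_{i\in\F_p}\in\F_p^p$ and $b\in\F_p$, maps $(i,y)$ to $(i+b,y+z_i)$. Its homomorphism is $\pi(z;b)=(\sum_iz_i,\,b)$.

\begin{figure}[ht]
\centering
\begin{tabular}{|l|c|l|}
\hline
\textbf{Component} & \textbf{Degree} & \textbf{Weight} (for $a,b\neq0$)\\
\hline
Parity component $E_j$ & $pj$ & $w(a)=\psi_j$\\
Substitution component $W$ & $p^2$ & $w(a,0)=\psi_p,\quad w(0,b)=\beta,\quad w(a,b)=\beta\psi_1$\\
\hline
\end{tabular}
\caption{The weights of the basic components. Here $\beta$ is a positive rational constant.}\label{fig:basic}
\end{figure}

\begin{proposition}[weights of basic components]\label{prop:basic}
The weights of $E_j$ and $W$ are those given in Figure~\ref{fig:basic}.
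\end{proposition}
\begin{proof}
For $z\in E_j$ we have $k^{\cyc(z)}=k^{pj}\kappa^{|z|}$, where $|z|$ is the number of nonzero coordinates. Let $\zeta$ be a primitive $p$-th root of unity. Then
\[
\sum_{\pi(z)=a}\kappa^{|z|}=\frac1p\sum_{u\in\F_p}\zeta^{-ua}\Big(1+\kappa\sum_{y\neq0}\zeta^{uy}\Big)^j
=\frac1p\Big((1+\mu)^j+(p\,\mathbf{1}_{a=0}-1)(1-\kappa)^j\Big).
\]
Dividing the value at $a\neq0$ by the value at $0$ gives $\psi_j$.

The elements of $W$ with $b=0$ form a copy of $E_p$, so $w(a,0)=\psi_p$. If $b\neq0$, then the core is rotated and we use the composition of cycles, as in the substitution rule of~\cite{BFKV}. The $p$-th power of $(z;b)$ maps $(i,y)$ to $(i,y+a)$, where $a=\sum_iz_i$. Hence $(z;b)$ has $p$ cycles of length $p$ if $a=0$, and a single cycle otherwise. This gives $f(0,b)=k^p$, and $f(a,b)=k$ for $a\neq0$. Setting $\beta:=k^p/f(0,0)$, we obtain $w(0,b)=\beta$ and $w(a,b)=\beta\kappa=\beta\psi_1$.
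\end{proof}

\subsection{Repulsion}\label{sec:repulsion}
Consider two variables $a,b\in\F_p$. Link a copy of $W$ to $(a,b)$, and link a copy of $E_1$ to each of $a$ and $b$. The total weight is $1$ if both variables are held at zero. Let $A$ be the total weight when only $a$ is free, $B$ when only $b$ is free, and $C$ when both are free. By Proposition~\ref{prop:basic},
\[
A=1+\mu\psi_p,\qquad B=1+\mu\beta,\qquad C=1+\mu\psi_p+\mu\beta+\mu^2\beta\psi_1.
\]

\begin{lemma}[repulsion]\label{lem:repulsion}
We have $A>1$, $B>1$, and $C<AB$.
\end{lemma}
\begin{proof}
The first two inequalities are clear, and $AB-C=\mu^2\beta(\psi_p-\psi_1)>0$.
\end{proof}

\begin{example}\label{ex:square}
\emph{Colorings of a square.} For $p=2$, the group $W$ is the dihedral group of order eight acting on four points. Let $G_1=\langle(12),(34)\rangle$ and $G_2=\langle(12)(34),(13)(24)\rangle$ be its subgroups defined by $b=0$ and by $a=0$. With $k=2$ one finds
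\[
N(G_1)\,N(G_2)=9\cdot7>10\cdot6=N(G_1\cap G_2)\,N(G_1G_2).
\]
\end{example}

The next proposition is not needed for the reductions. It shows that Lemma~\ref{lem:repulsion} and Example~\ref{ex:square} have no abelian counterpart.

\begin{proposition}[abelian groups]\label{prop:abelian}
If $G_1$ and $G_2$ are subgroups of an abelian permutation group $G$, then $N(G_1)N(G_2)\leq N(G_1\cap G_2)N(G_1G_2)$.
\end{proposition}
\begin{proof}
The permutation representation of $G$ is a sum of linear characters $\chi_1,\dots,\chi_n$. The number $\cyc(g)$ is the dimension of the fixed space of $g$, that is, the number of $i$ with $\chi_i(g)=1$. For $J\subseteq\{1,\dots,n\}$, put $K_J:=\bigcap_{i\in J}\ker\chi_i$. Expanding $k^{\cyc(g)}=\prod_i(1+(k-1)\mathbf{1}_{\chi_i(g)=1})$ gives, for every subgroup $U$,
\[
N(U)=\sum_J\nu_U(J),\qquad\text{where }\ \nu_U(J):=(k-1)^{|J|}\,\frac{|U\cap K_J|}{|U|}.
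\]
Let $X=G_1\cap K_J$ and $Y=G_2\cap K_{J'}$. Then $X\cap Y=G_1\cap G_2\cap K_{J\cup J'}$ and $XY\subseteq G_1G_2\cap K_{J\cap J'}$. From $|X||Y|=|X\cap Y||XY|$ and $|G_1||G_2|=|G_1\cap G_2||G_1G_2|$ we get
\[
\nu_{G_1}(J)\,\nu_{G_2}(J')\leq\nu_{G_1\cap G_2}(J\cup J')\,\nu_{G_1G_2}(J\cap J').
\]
By the four functions theorem~\cite{AD}, this inequality for all $J,J'$ implies the same inequality for the four sums.
\end{proof}

\section{Application to Enumeration}\label{sec:enum}

We now associate a group $G_H$ with each $3$-regular graph $H$. Every vertex receives a block of variables. Substitution components make adjacent blocks repel each other, and parity components charge a fixed price for a block that is not zero.

\subsection{Choice of the constants}
Let $\epsilon$ be as in Proposition~\ref{prop:gap}, and put $\delta:=\epsilon/9$. We choose the following positive integers, in this order.
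\begin{itemize}
\item The integer $\Lambda$ satisfies $\Lambda^\delta\geq4$.
\item The integer $t$ satisfies $(AB)^{3t}>2\Lambda$ and $\eta:=(C/(AB))^{2t}\leq(2\Lambda)^{-2}$. It exists by Lemma~\ref{lem:repulsion}. We put $L:=6t$ and $M:=p^L-p^{L-1}$.
\item The integer $j$ satisfies $\psi_j^M\geq1/2$. It exists because $\psi_j$ tends to $1$.
\item The integer $r$ is the least one with $\psi_j^{rM}(AB)^{3t}\leq2\Lambda$. It exists because $\psi_j<1$.
\end{itemize}
Set $\theta:=\psi_j^{rM}$ and $\lambda:=\theta(AB)^{3t}$. The choice of $j$ and the minimality of $r$ give $\Lambda<\lambda\leq2\Lambda$. Hence
\begin{equation}\label{eq:constants}
0<\theta<1,\qquad\lambda^\delta\geq4,\qquad\eta\leq\lambda^{-2}.
\end{equation}
All these numbers are rational, and none depends on $H$.

\subsection{The group of a graph}
Let $H$ be a $3$-regular graph with $m$ vertices. For each vertex $v$, each neighbor $u$ of $v$, and each $1\leq i\leq t$, take two variables $a_{v,u,i}$ and $b_{v,u,i}$ with values in $\F_p$. The $L$ variables with first index $v$ form a vector $q_v\in\F_p^L$. Let $Q$ be the space of all vectors $q=(q_v)_v$.

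\begin{definition}\label{def:GH}
The group $G_H$ is the linked product of the following components.
\begin{enumerate}
\item For each variable, one copy of $E_1$ linked to this variable.
\item For each ordered pair $(u,v)$ of adjacent vertices and each $1\leq i\leq t$, one copy of $W$ linked to $(a_{u,v,i},b_{v,u,i})$.
\item For each vertex $v$ and each nonzero linear form $\xi$ on $\F_p^L$, $r$ copies of $E_j$ linked to $\xi(q_v)$.
\end{enumerate}
\end{definition}

The links in (1) ensure that the kernels intersect in $\{0\}$. Each component in (1) acts on a flag of $G_H$, and the $L$ flags of the variables in $q_v$ are called the \emph{flags of $v$}. Each variable occurs in exactly one link in (2).

The group $G_H$ belongs to $\cG_p$. Its degree is $n=n_0m$, with the constant $n_0=pL+3tp^2+pjr(p^L-1)$. Since the components have bounded size, generators of $G_H$ can be computed from $H$ in polynomial time.

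Let $w(q)$ be the product of the weights of all the components in the state $q$, and put $Z:=\sum_{q\in Q}w(q)$. By Proposition~\ref{prop:product},
\begin{equation}\label{eq:NZ}
N(G_H)=R^mZ
\end{equation}
for a positive rational constant $R$, and the state $q$ has P\'olya-Boltzmann probability $w(q)/Z$.

\subsection{The distribution of the support}
The \emph{support} of a state is $\supp(q):=\{v\mid q_v\neq0\}$. We write $\alpha$ for $\alpha(H)$, and define the \emph{defect} of a set $T$ of vertices as
\[
d(T):=\alpha-|T|+2e(T).
\]
By~\eqref{eq:alpha}, we have
\begin{equation}\label{eq:defect}
d(T)\geq e(T)\geq0\qquad\text{and}\qquad d(T)\geq\alpha-|T|.
\end{equation}

\begin{proposition}[concentration on large independent sets]\label{prop:hardcore}
We have $\lambda^\alpha\leq Z\leq2^m\lambda^\alpha$. Moreover, if $g$ follows the P\'olya-Boltzmann distribution on $G_H$, then
\[
\mathbb{P}\big(d(\supp(\varphi(g)))\geq\delta m\big)\leq2^{-m}.
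\]
\end{proposition}
\begin{proof}
If $q_v\neq0$, then exactly $M$ linear forms are nonzero at $q_v$. So the components in (3) that belong to $v$ contribute the factor $\psi_j^{rM}=\theta$ if $q_v\neq0$, and the factor $1$ otherwise. Thus
\[
w(q)=\theta^{|\supp(q)|}\,w'(q),
\]
where $w'(q)$ is the product of the weights of the components in (1) and (2).

Fix a set $T$ of vertices. The sum of $w'(q)$ over the states with $\supp(q)\subseteq T$ factorizes over the copies of $W$, because distinct copies involve distinct variables. By Section~\ref{sec:repulsion}, a copy that belongs to the ordered pair $(u,v)$ contributes $C$ if both vertices are in $T$, $A$ if only $u$ is, $B$ if only $v$ is, and $1$ otherwise. There are $2e(T)$ ordered pairs of the first kind, and $3|T|-2e(T)$ of each of the next two kinds. Therefore
\begin{equation}\label{eq:factor}
\sum_{\supp(q)\subseteq T}w'(q)=(AB)^{t(3|T|-2e(T))}\,C^{2te(T)}=(AB)^{3t|T|}\,\eta^{e(T)}.
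\end{equation}

Let $T$ be a maximum independent set. Since $\theta<1$, we have $w(q)\geq\theta^\alpha w'(q)$ whenever $\supp(q)\subseteq T$. So~\eqref{eq:factor} yields $Z\geq\theta^\alpha(AB)^{3t\alpha}=\lambda^\alpha$.

For an arbitrary set $T$, Equations~\eqref{eq:factor} and~\eqref{eq:constants} give
\[
\sum_{\supp(q)=T}w(q)\leq\lambda^{|T|}\eta^{e(T)}\leq\lambda^{|T|-2e(T)}=\lambda^{\alpha-d(T)}.
\]
Summing over the $2^m$ sets $T$ and using $d(T)\geq0$, we get $Z\leq2^m\lambda^\alpha$. Summing only over the sets with $d(T)\geq\delta m$ and dividing by $Z\geq\lambda^\alpha$, we get a probability of at most $2^m\lambda^{-\delta m}\leq2^{-m}$.
\end{proof}

\subsection{Hardness of approximate counting}

\begin{theorem}[counting orbits]\label{thm:count}
For every integer $k\geq2$ and every prime $p$ there is $\gamma>0$ such that the following problem is NP-hard: given a group $G\in\cG_p$ of degree $n$, output a number between $2^{-\gamma n}N(G)$ and $2^{\gamma n}N(G)$.
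\end{theorem}
\begin{proof}
Given an instance $(H,s)$ of the problem in Proposition~\ref{prop:gap}, compute generators of $G_H$ and the rational number $y:=R^m\lambda^s$. If $\alpha\geq s$, then $N(G_H)\geq y$, by~\eqref{eq:NZ} and Proposition~\ref{prop:hardcore}. If $\alpha\leq s-\epsilon m=s-9\delta m$, then
\[
N(G_H)\leq2^m\lambda^{-9\delta m}y\leq2^{-17m}y.
\]
An approximation within a factor $2^{8m}$ is at least $2^{-8m}y$ in the first case, and at most $2^{-9m}y$ in the second. So the theorem holds with $\gamma:=8/n_0$.
\end{proof}

\begin{remark}
The proof uses only the formula~\eqref{eq:polya}, so it applies to every fixed rational $k>1$. Also, for $k=2$ the number $N(G)$ is the sum over $i$ of the numbers of orbits of $G$ on $i$-element sets of positions. Hence these numbers are also NP-hard to approximate within a factor $2^{\gamma n}$, when $i$ is part of the input.
\end{remark}

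\section{Application to Random Generation}\label{sec:sampling}

Proposition~\ref{prop:hardcore} concerns a random group element, whereas a sampler for orbits returns a word. In this section we pass from one to the other, in the language of cycle pointing.

\subsection{Reading a word}

\begin{definition}
For a word $x$ on the positions of $G_H$, let $P(x)$ be the set of vertices $v$ of $H$ such that $x$ can be pointed in some flag of $v$.
\end{definition}

The set $P(x)$ depends only on the orbit of $x$. An element $g$ acts nontrivially on a flag of $v$ if and only if the corresponding variable is nonzero in $\varphi(g)$. Hence
\begin{equation}\label{eq:P}
P(x)=\bigcup_{g\in\Aut(x)}\supp(\varphi(g)).
\end{equation}

\begin{figure}[ht]
\centering
\begin{tabular}{|l|}
\hline
\\[-.25cm]
\textbf{Algorithm} \textsc{Decode}$(H,x)$:\\
\hspace{.6cm}For each component $i$ of $G_H$, compute the subspace $S_i$ of Proposition~\ref{prop:product};\\
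\hspace{.6cm}Compute a basis of $\{q\in Q\mid\ell_i(q)\in S_i\text{ for all }i\}$;\\
\hspace{.6cm}$T\leftarrow$ the union of the supports of the basis vectors;\\
\hspace{.6cm}\textbf{while} $T$ contains both ends of an edge \textbf{do} delete one of them from $T$;\\
\textbf{return} $T$.\\[.1cm]
\hline
\end{tabular}
\caption{The algorithm that extracts an independent set from a word.}\label{fig:decode}
\end{figure}

\begin{proposition}[decoding]\label{prop:decode}
The algorithm in Figure~\ref{fig:decode} runs in polynomial time and returns an independent set of $H$. For all but a proportion $8\cdot2^{-m}$ of the orbits of $G_H$, and for every word $x$ in such an orbit, this set has more than $\alpha-\epsilon m$ vertices.
\end{proposition}
\begin{proof}
Each $S_i$ is found by exhaustive search in a group of bounded size, and the basis is found by Gaussian elimination. By Proposition~\ref{prop:product}(3) and Equation~\eqref{eq:P}, the initial value of $T$ is $P(x)$. The output is thus an independent set with at least $|P(x)|-e(P(x))$ vertices.

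Call the orbit of $x$ \emph{bad} if $|P(x)|\leq\alpha-\delta m$ or $e(P(x))\geq8\delta m$. If the orbit is not bad, then the output has more than $\alpha-9\delta m=\alpha-\epsilon m$ vertices. It remains to bound the proportion of bad orbits.

Write $T_g:=\supp(\varphi(g))$, and let $E$ be the set of $g\in G_H$ with $d(T_g)\geq\delta m$. This set is closed under conjugation. We claim that if the orbit of $x$ is bad, then at least one eighth of the automorphisms of $x$ lie in $E$. Note that $T_g\subseteq P(x)$ for all $g\in\Aut(x)$.

If $|P(x)|\leq\alpha-\delta m$, then every automorphism lies in $E$, by~\eqref{eq:defect}. Suppose now that $h:=e(P(x))\geq8\delta m$, and let $g$ be uniform in $\Aut(x)$. For each edge $uv$ inside $P(x)$, the word $x$ can be pointed in a flag of $u$ and in a flag of $v$. By Lemma~\ref{lem:point}, both $u$ and $v$ lie in $T_g$ with probability at least $1/4$. So $e(T_g)$ has expectation at least $h/4$. Since $e(T_g)\leq h$, we have $e(T_g)\geq h/8\geq\delta m$ with probability at least $1/8$. In that event $g\in E$, again by~\eqref{eq:defect}. This proves the claim.

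By Lemma~\ref{lem:sym}, the proportion of bad orbits is at most $8\,\mathbb{P}(E)$, which is at most $8\cdot2^{-m}$ by Proposition~\ref{prop:hardcore}.
\end{proof}

\subsection{Hardness of sampling}

\begin{theorem}[sampling orbits]\label{thm:sample}
Fix an integer $k\geq2$, a prime $p$, and an integer $D\geq1$. Suppose that a randomized polynomial-time algorithm, given any group $G\in\cG_p$ of sufficiently large degree $n$, outputs a word whose orbit is within total variation distance $1-n^{-D}$ of a uniformly random orbit. Then $\NP=\RP$.
\end{theorem}
\begin{proof}
Let $(H,s)$ be an instance of the problem in Proposition~\ref{prop:gap}. We may assume that $m$ is large, since bounded instances can be solved directly. Run the sampler independently $2n^D$ times on $G_H$, and apply \textsc{Decode} to each output. Accept if one of the resulting independent sets has more than $s-\epsilon m$ vertices.

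If $\alpha\leq s-\epsilon m$, then we never accept. If $\alpha\geq s$, then by Proposition~\ref{prop:decode} each run succeeds with probability at least
\[
(1-8\cdot2^{-m})-(1-n^{-D})\geq\tfrac12n^{-D},
\]
where we use that $n=n_0m$ and that $m$ is large. So we accept with probability greater than $1/2$. This is a polynomial-time algorithm with one-sided error for an NP-hard problem.
\end{proof}

\subsection{The complete answer}
A \emph{fully polynomial randomized approximation scheme} for $N(G)$ takes $G$ and $\tau>0$ and returns, with probability at least $3/4$, a value within a factor $e^\tau$ of $N(G)$. An \emph{almost uniform sampler} takes $G$ and $\tau>0$ and returns a word whose orbit is within total variation distance $\tau$ of uniform. Both must run in time polynomial in the size of the input and in $1/\tau$.

\begin{theorem}\label{thm:equiv}
For every integer $k\geq2$, the following statements are equivalent.
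\begin{enumerate}
\item There is a fully polynomial randomized approximation scheme for the number of orbits of an arbitrary permutation group on words over $k$ letters.
\item There is an almost uniform sampler for these orbits.
\item $\NP=\RP$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:count}, statement (1) implies $\NP\subseteq\mathrm{BPP}$, which is equivalent to $\NP=\RP$. By Theorem~\ref{thm:sample}, statement (2) implies (3).

Conversely, the order of $G$ can be computed and membership in $G$ can be tested in polynomial time~\cite{FHL}. So the symmetries $(x,g)$ can be recognized in polynomial time. With an NP oracle, the witnesses of any polynomial-time relation can be approximately counted and almost uniformly sampled in randomized polynomial time~\cite{St,JVV}. If $\NP=\RP$, then the oracle can be simulated with negligible error. Since each orbit gives rise to $|G|$ symmetries (Lemma~\ref{lem:sym}), statements (1) and (2) follow.
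\end{proof}

\begin{remark}
For $p=2$, the groups $G_H$ are subgroups of direct products of groups of order two and dihedral groups of order eight, so they are nilpotent of class at most two. For abelian groups our method fails, by Proposition~\ref{prop:abelian}, and we do not improve on the \#BIS-hardness of~\cite{GJ13}. We also leave open the case where $G$ is the full automorphism group of a graph, acting on its vertices.
\end{remark}

\end{document}
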